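\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\title[Hartshorne's conjecture and equations of small degree]{Hartshorne's conjecture for manifolds defined by equations of small degree}
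\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X \subset \BP^{n+c}$ be a nonsingular variety of dimension $n$, defined scheme-theoretically by equations of degree at most $d$. We prove that $X$ is a complete intersection if $n > dc$. For $d=2$ this is a theorem of Ionescu and Russo. For $d \geq 3$ it improves the bound $n \geq (2d-1)c$ of Bertram, Ein and Lazarsfeld. The proof has two parts. The lines on $X$ through one point force the Chern roots of the normal bundle to be integers, and osculating lines then produce equations of these degrees which are transversal along $X$. The second part also applies to nonsingular limits of complete intersections.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Let $X \subset \BP^N$ be a nonsingular irreducible variety of dimension $n$ and codimension $c$. Hartshorne's conjecture (\cite{H}) predicts that $X$ is a complete intersection when $n > 2c$. It is open even for $c=2$, and the known cases impose some bound on the complexity of $X$. Barth and Van de Ven (\cite{BV}), Ran (\cite{R}) and Erman, Sam and Snowden (\cite{ESS}) have results in terms of the degree of $X$, while Faltings (\cite{Fa}) has one in terms of the number of equations.

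Suppose instead that we bound the degrees of the equations, so that $X$ is defined scheme-theoretically by forms of degree at most $d$. Two results are available in arbitrary codimension.
\begin{itemize}
\item[(1)] Bertram, Ein and Lazarsfeld (\cite{BEL}) proved that $X$ is a complete intersection if $N \geq 2dc$, that is, if $n \geq (2d-1)c$.
\item[(2)] Ionescu and Russo (\cite{IR}) proved that for $d=2$ it is enough to have $n > 2c$. Thus the conjecture holds for quadratic equations.
\end{itemize}

The purpose of this paper is to extend (2) to all degrees.

\begin{theorem}\label{t.intro}
Let $X \subset \BP^{n+c}$ be a nonsingular irreducible variety of dimension $n$, defined scheme-theoretically by equations of degree at most $d$. If
$$ n > dc, $$
then $X$ is a complete intersection.
\end{theorem}

This does not prove Hartshorne's conjecture in full. For cubic equations, it lowers the bound in (1) from $n \geq 5c$ to $n \geq 3c+1$, and it says nothing about the range $2c < n \leq 3c$.

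Theorem \ref{t.intro} follows from a stronger criterion, stated in Section \ref{s.statement}, which involves only $c$ equations and their behavior at a single point of $X$. After collecting some facts on Chern classes in Section \ref{s.review}, we prove the criterion in two steps. In Section \ref{s.roots}, we restrict the Jacobian matrix of the $c$ equations to the lines on $X$ through the given point. Its cokernel yields a difference equation for the Chern polynomial of the normal bundle, from which it follows that the roots are integers. In Section \ref{s.osculating}, we show that these integers are the degrees of a system of generators of the ideal of $X$. The two steps are combined in Section \ref{s.proof}, and Section \ref{s.limits} gives an application to limits of complete intersections.

Both steps build on earlier ideas. The lines through a point are a main tool in \cite{BV} and \cite{IR}. Turning a relation among Chern classes into an identity of polynomials is a device used in \cite{Fa}, and in \cite{EHS} for uniform bundles. The link between multisecant lines and the top Chern classes of the twists of the normal bundle is due to Ran (\cite{R}) in codimension two.

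\bigskip
The ground field is $\C$. By a manifold we mean a nonsingular irreducible projective variety, and Chern classes are taken in rational cohomology.

\section{Statement of the criterion}\label{s.statement}

\begin{notation}\label{n.basic}
Throughout, $X \subset \BP^N$ is a manifold of dimension $n$ and codimension $c \geq 1$. We write $S$ for the homogeneous coordinate ring of $\BP^N$, $I \subset S$ for the ideal of $X$ and $\sI_X$ for its ideal sheaf. The normal bundle of $X$ is $\sN$ and the hyperplane class is $h \in H^2(X, \Q)$. A form $F \in I_e$ determines a section
$$dF \in H^0(X, \sN^*(e)), \qquad \sN^* = \sI_X/\sI_X^2.$$
\end{notation}

\begin{definition}\label{d.transversal}
Forms $F_1, \ldots, F_k \in I$ are {\em transversal at} $x \in X$ if $dF_1, \ldots, dF_k$ are linearly independent at $x$. They are {\em transversal along} $X$ if this holds at every point of $X$.
\end{definition}

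\begin{example}\label{e.scheme}
Suppose that $X$ is defined scheme-theoretically by forms of degrees $d_1 \geq \cdots \geq d_m$. Their differentials span the fiber of $\sN^*$ at any given point $x$. So some $c$ of the forms are transversal at $x$, and the sum of their degrees is at most $d_1 + \cdots + d_c$.
\end{example}

Here is our criterion.

\begin{theorem}\label{t.main}
Let $X \subset \BP^{n+c}$ be a manifold of dimension $n \geq 3c-2$. Suppose that there are forms $G_1, \ldots, G_c \in I$ which are transversal at some point of $X$ and satisfy
$$ \deg G_1 + \cdots + \deg G_c < n. $$
Then $X$ is a complete intersection.
\end{theorem}

The forms $G_i$ need not generate $I$. Their common zero locus may have other components, on which nothing is assumed.

\begin{example}\label{e.boundary}
The Grassmannian ${\rm Gr}(2,5) \subset \BP^9$ and the 10-dimensional spinor variety in $\BP^{15}$ are defined by quadrics, satisfy $n = 2c$ and are not complete intersections. So the inequality in Theorem \ref{t.intro} is optimal for $d=2$. For $d \geq 3$, Hartshorne's conjecture predicts that it is not.
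\end{example}

\section{Review of results on Chern classes}\label{s.review}

\begin{definition}\label{d.polynomial}
Let $Y$ be a manifold, let $\eta \in H^2(Y, \Q)$ and let $E$ be a vector bundle of rank $r$ on $Y$. Assume that $\eta^r \neq 0$ and that $c_i(E) = \gamma_i \eta^i$ with $\gamma_i \in \Q$ for $0 \leq i \leq r$. The numbers $\gamma_i$ are then unique, and we set
$$ P_E(t) = \sum_{i=0}^r (-1)^i \gamma_i t^{r-i} \in \Q[t]. $$
The {\em roots} of $E$ are the complex roots of this monic polynomial, counted with multiplicities. On $X$, we always take $\eta = h$.
\end{definition}

If $M$ is a line bundle with $c_1(M) = \eta$, then $P_{E \otimes M}(t) = P_E(t-1)$. For a complete intersection $X$ of multidegree $(e_1, \ldots, e_c)$ with $c \leq n$, the roots of $\sN$ are $e_1, \ldots, e_c$.

We will need the following classical facts.

\begin{theorem}\label{t.classical}
In Notation \ref{n.basic}, the following hold.
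\begin{itemize}
\item[(1)] {\rm (Barth, \cite{B})} The restriction map $H^j(\BP^N, \Q) \to H^j(X, \Q)$ is an isomorphism for $j \leq n-c$.
\item[(2)] {\rm (Self-intersection formula, Corollary 6.3 in \cite{Fu})} We have $c_c(\sN) = (\deg X)\, h^c$.
\item[(3)] {\rm (Example 12.1.7 in \cite{Fu})} A globally generated vector bundle $E$ on $X$ satisfies $c_i(E) \cdot h^{n-i} \geq 0$ for $0 \leq i \leq n$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c.Barth}
If $n \geq 3c-2$, then $P_{\sN}$ is defined and all its real roots are at least $1$.
\end{corollary}

\begin{proof}
We have $c \leq n$, so $h^c \neq 0$. For $i \leq c-1$, the inequality $2i \leq n-c$ and Theorem \ref{t.classical} (1) give $c_i(\sN) \in \Q h^i$. For $i=c$, use Theorem \ref{t.classical} (2). Thus $P_{\sN}$ is defined. Denote its roots by $e_1, \ldots, e_c$.

The bundle $\sN(-1)$ is a quotient of $T_{\BP^N}(-1)|_X$, so it is globally generated. By Theorem \ref{t.classical} (3), the monic polynomial $\prod_i (t + e_i -1)$ has nonnegative coefficients. Hence it has no positive root.
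\end{proof}

\section{Integrality of the roots of the normal bundle}\label{s.roots}

The goal of this section is the following.

\begin{theorem}\label{t.roots}
Under the assumptions of Theorem \ref{t.main}, the roots $e_1, \ldots, e_c$ of $\sN$ are positive integers and $e_1 + \cdots + e_c < n$.
\end{theorem}

\begin{notation}\label{n.jacobian}
Keep the assumptions of Theorem \ref{t.main} and fix a point $x \in X$ at which $G_1, \ldots, G_c$ are transversal. Set
$$ d_i = \deg G_i, \qquad D = d_1 + \cdots + d_c \leq n-1, \qquad E = \bigoplus_{i=1}^c \sO_X(d_i). $$
The differentials of the $G_i$ define a homomorphism
$$ \varphi = (dG_1, \ldots, dG_c) : E^* \longrightarrow \sN^* $$
between vector bundles of rank $c$, which is an isomorphism at $x$. By Corollary \ref{c.Barth}, we can define $a \in \Q$ by $c_1(\sN) = (D-a)h$.
\end{notation}

\begin{lemma}\label{l.lines}
The number $a$ is a nonnegative integer, and the following hold.
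\begin{itemize}
\item[(1)] For each line $\ell \subset X$ through $x$, the map of sheaves $\varphi|_{\ell}$ is injective and its cokernel has length $a$.
\item[(2)] The variety of lines on $X$ through $x$ is nonempty and has dimension at least $a+c$.
\end{itemize}
\end{lemma}

\begin{proof}
The scheme $G_1 = \cdots = G_c = 0$ is nonsingular of dimension $n$ at $x$, so it coincides with $X$ near $x$. Therefore a line through $x$ lies on $X$ as soon as all the $G_i$ vanish on it. This amounts to $D$ homogeneous equations of positive degree on the space $\BP^{N-1}$ of lines through $x$. Since $D \leq N-1$, such a line exists.

Let $\ell$ be any such line. Then $\det \varphi|_{\ell}$ is a section of a line bundle of degree $a$ on $\ell$, and it does not vanish at $x$. This shows that $a$ is a nonnegative integer and proves (1).

The space of morphisms $\BP^1 \to X$ sending $0$ to $x$ has dimension at least $-K_X \cdot \ell$ at a parametrization of $\ell$ (Theorem II.1.7 in \cite{K}). The automorphisms of $\BP^1$ fixing $0$ form a group of dimension 2. Hence the lines on $X$ through $x$ form a family of dimension at least
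$$ -K_X \cdot \ell - 2 = N - 1 - D + a \geq c + a. $$
This proves (2).
\end{proof}

The point of Lemma \ref{l.lines} is that the same number $a$ occurs in (1) and (2). We will use (1) to obtain a relation between bundles of rank $a+c$, and (2) to read off all of their Chern classes.

\begin{notation}\label{n.family}
Let $Y$ be a resolution of singularities of an irreducible component of the variety of lines on $X$ through $x$, with $\dim Y \geq a+c$. Let
$$ \pi: \sU \to Y, \qquad \mu: \sU \to X $$
be the universal $\BP^1$-bundle and its evaluation map. Fix a hyperplane $H \subset \BP^N$ with $x \notin H$. Then $\pi$ has two disjoint sections: $\Sigma_0$, which $\mu$ sends to $x$, and $\Sigma_{\infty} = \mu^{-1}(H)$. Let $\gamma: Y \cong \Sigma_{\infty} \to X$ be the restriction of $\mu$, and set
$$ M = \gamma^* \sO_X(1), \qquad \eta = c_1(M). $$
A line through $x$ is determined by its intersection with $H$. So $\gamma$ is birational onto its image, and
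\begin{equation}\label{e.eta}
\eta^{a+c} \neq 0.
\end{equation}
\end{notation}

\begin{proposition}\label{p.A}
There is a vector bundle $A$ of rank $a$ on $Y$ such that
\begin{itemize}
\item[(1)] $c_i(A) \in \Q \eta^i$ for all $i$; and
\item[(2)] $[\gamma^* \sN] + [A \otimes M] = [\gamma^* E] + [A]$ in the Grothendieck group of $Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Define a coherent sheaf $\sC$ on $\sU$ by the exact sequence
\begin{equation}\label{e.C}
0 \longrightarrow \mu^* E^* \stackrel{\mu^* \varphi}{\longrightarrow} \mu^* \sN^* \longrightarrow \sC \longrightarrow 0.
\end{equation}
By Lemma \ref{l.lines} (1), the first map stays injective on every fiber of $\pi$. So $\sC$ is flat over $Y$ and its restriction to every fiber has length $a$. It follows that $B = \pi_* \sC$ is locally free of rank $a$ and that the higher direct images of $\sC$ vanish. We take $A = B^*$.

The line bundle $\sO_{\sU}(\Sigma_{\infty} - \Sigma_0)$ has degree zero on the fibers of $\pi$, so it comes from $Y$. Restricting it to $\Sigma_{\infty}$, we find
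\begin{equation}\label{e.sections}
\mu^* \sO_X(1) = \sO_{\sU}(\Sigma_{\infty}) \cong \sO_{\sU}(\Sigma_0) \otimes \pi^* M.
\end{equation}

To prove (1), put $\xi = \mu^* h = [\Sigma_{\infty}]$. By \eqref{e.C} and Corollary \ref{c.Barth}, the Chern character of $\sC$ is a polynomial in $\xi$. By \eqref{e.sections}, the relative tangent bundle satisfies
$$ c_1(T_{\pi}) = [\Sigma_0] + [\Sigma_{\infty}] = 2 \xi - \pi^* \eta. $$
Moreover $\pi_* 1 = 0$ and $\pi_* \xi^{i} = \eta^{i-1}$ for $i \geq 1$. The Grothendieck--Riemann--Roch formula
$$ {\rm ch}(B) = \pi_* \left( {\rm ch}(\sC) \cdot {\rm td}(T_{\pi}) \right) $$
now shows that ${\rm ch}(B)$ is a polynomial in $\eta$. This implies (1).

To prove (2), we compute the direct image of $[\sC] - [\sC(-\Sigma_{\infty})]$ in the Grothendieck group of $Y$ in two ways. This class is the product of $[\sC] = [\mu^* \sN^*] - [\mu^* E^*]$ and $[\sO_{\Sigma_{\infty}}]$, so its direct image is
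$$ [\gamma^* \sN^*] - [\gamma^* E^*]. $$
On the other hand, the support of $\sC$ is disjoint from $\Sigma_0$, because $\varphi$ is an isomorphism at $x$. Hence $\sC(-\Sigma_0) \cong \sC$, and \eqref{e.sections} gives $\sC(-\Sigma_{\infty}) \cong \sC \otimes \pi^* M^{-1}$. So the direct image is also
$$ [B] - [B \otimes M^{-1}]. $$
Equating the two expressions and taking duals, we obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.roots}]
Take total Chern classes in Proposition \ref{p.A} (2). Each side becomes a polynomial in $\eta$ of degree at most $a+c$, and by \eqref{e.eta} the coefficients of these two polynomials agree. Thus
\begin{equation}\label{e.difference}
P_{\sN}(t) \, P_A(t-1) = P_A(t) \prod_{i=1}^c (t - d_i) \quad \mbox{ in } \Q[t].
\end{equation}
Let $\alpha_1, \ldots, \alpha_a$ be the roots of $A$. Then \eqref{e.difference} is an equality of multisets
$$ \{ e_1, \ldots, e_c, \alpha_1 + 1, \ldots, \alpha_a + 1 \} = \{ d_1, \ldots, d_c, \alpha_1, \ldots, \alpha_a \}. $$
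In $\C/\Z$, the terms involving the $\alpha_j$ cancel and the $d_i$ become zero. Hence every $e_i$ is an integer. It is positive by Corollary \ref{c.Barth}. Finally, $e_1 + \cdots + e_c = D - a < n$.
\end{proof}

\section{Osculating lines and transversal equations}\label{s.osculating}

In this section we recognize complete intersections by the Chern classes of the normal bundle. The assumption $n \geq 3c-2$ is not needed here.

\begin{condition}\label{c.numerical}
There are integers $1 \leq e_1 \leq \cdots \leq e_c$ with $e_1 + \cdots + e_c \leq n$ such that the total Chern class of $\sN$ is $\prod_{i=1}^c (1 + e_i h)$.
\end{condition}

\begin{theorem}\label{t.numerical}
A manifold $X \subset \BP^N$ satisfying Condition \ref{c.numerical} is a complete intersection of multidegree $(e_1, \ldots, e_c)$.
\end{theorem}

We assume Condition \ref{c.numerical} for the rest of the section. Note that it implies $c \leq n$. The equations of $X$ will be constructed one at a time, in order of increasing degree. Their existence comes from the next lemma.

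\begin{lemma}\label{l.Hilbert}
We have
$$ \sum_{j \geq 0} h^0(X, \sO_X(j)) \, q^j = \frac{\prod_{i=1}^c (1 - q^{e_i})}{(1-q)^{N+1}}. $$
\end{lemma}

\begin{proof}
The formula holds for a nonsingular complete intersection $X' \subset \BP^N$ of multidegree $(e_1, \ldots, e_c)$. The Todd classes of $X$ and $X'$ are given by the same polynomial in $h$. Since $h^c \neq 0$, Theorem \ref{t.classical} (2) gives $\deg X = e_1 \cdots e_c = \deg X'$. So $\chi(\sO_X(j)) = \chi(\sO_{X'}(j))$ for all $j$ by Riemann--Roch. The anticanonical class of either variety is $(N+1 - \sum e_i) h$, which is ample. By Kodaira vanishing, $\chi = h^0$ on both for $j \geq 0$.
\end{proof}

\begin{notation}\label{n.Z}
Let $0 \leq k \leq c$ and let $F_1, \ldots, F_k \in I$ be forms of degrees $e_1, \ldots, e_k$ which are transversal along $X$. Denote by $J \subset I$ the ideal that they generate and by $Z \subset \BP^N$ the scheme that they define. Then $Z$ is nonsingular of codimension $k$ at each point of $X$. The normal bundle $\sN'$ of $X$ in $Z$ has rank $r = c-k$, and it is the kernel of a surjection $\sN \to \bigoplus_{i \leq k} \sO_X(e_i)$. Consequently,
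\begin{equation}\label{e.top}
c_r(\sN'(-j)) = \prod_{i=k+1}^c (e_i - j) \cdot h^r \quad \mbox{ for all } j \in \Z.
\end{equation}
\end{notation}

\begin{lemma}\label{l.Z}
In Notation \ref{n.Z}, the following hold.
\begin{itemize}
\item[(1)] The forms $F_1, \ldots, F_k$ are a regular sequence and $J$ is a radical ideal.
\item[(2)] If $k = c$, then $J = I$.
\item[(3)] If $k < c$, then there is a form $F \in I \setminus J$ of degree $e_{k+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Every irreducible component of $Z$ has codimension at most $k \leq n$, so it meets $X$. Hence it has codimension exactly $k$, and $Z$ is generically reduced along it. As a complete intersection ideal has no embedded primes, we get (1). If $k=c$, then $Z$ coincides with $X$ in a neighborhood of $X$, so it has no other component. This gives (2).

For (3), put $e = e_{k+1}$. By (1) and Lemma \ref{l.Hilbert},
$$ \sum_{j \geq 0} h^0(X, \sO_X(j)) \, q^j = \prod_{i=k+1}^c (1 - q^{e_i}) \cdot \sum_{j \geq 0} \dim (S/J)_j \, q^j. $$
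The product on the right has the form $1 - m q^e + (\mbox{higher terms})$ with $m \geq 1$. Therefore
$$ \dim (S/I)_e \leq h^0(X, \sO_X(e)) = \dim (S/J)_e - m, $$
which proves (3).
\end{proof}

It remains to see that the new equation is transversal to the old ones. By \eqref{e.top}, its differential is a section of a bundle with zero top Chern class. This alone does not exclude a zero locus of excess dimension, and for that we use osculating lines.

\begin{definition}\label{d.contact}
In Notation \ref{n.Z}, assume $k<c$ and fix a point $z \in Z \setminus X$. We use the same letter for a point of $\BP^N$ and for a vector representing it. For $j \geq 1$, let $\Gamma_j \subset X$ be the closed set of points $y \in X$ such that
\begin{itemize}
\item[(i)] the line joining $y$ and $z$ is contained in $Z$; and
\item[(ii)] this line has contact of order at least $j$ with $X$ at $y$, that is, $G(y + \tau z) \equiv 0 \bmod \tau^j$ for all $G \in I$.
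\end{itemize}
\end{definition}

\begin{proposition}\label{p.contact}
Let $1 \leq j \leq e_{k+1}$. Then $\Gamma_j$ meets every irreducible closed subvariety $W \subset X$ with
\begin{equation}\label{e.dimW}
\dim W \geq \sum_{i=1}^k (e_i - 1) + (j-1) r.
\end{equation}
\end{proposition}

\begin{proof}
For $l = 1, \ldots, j$, we will find a nonempty irreducible closed subvariety
$$ T_l \subset W \cap \Gamma_l \quad \mbox{ with } \quad \dim T_l \geq (j-l) r. $$

For $l=1$, condition (ii) is automatic. Let $y \in X$ and $i \leq k$. In the polynomial $F_i(y + \tau z)$, the constant term $F_i(y)$ and the coefficient $F_i(z)$ of $\tau^{e_i}$ vanish. The other $e_i - 1$ coefficients are forms of positive degree in $y$. So $\Gamma_1$ is cut out in $X$ by $\sum_{i \leq k} (e_i - 1)$ forms of positive degree, and $T_1$ exists by \eqref{e.dimW}.

Suppose that $T_l$ has been found and $l < j$. Regard a local section $g$ of $\sI_X$ as a homogeneous rational function of degree $0$. For $y \in T_l$ we have an expansion
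$$ g(y + \tau z) = \sigma(g)(y) \, \tau^l + O(\tau^{l+1}), $$
in which $\sigma(g)$ is regular and homogeneous of degree $-l$ in $y$. Since the terms of lower order vanish, the map
$$ \sigma: \sI_X \longrightarrow \sO_{T_l}(-l) $$
is $\sO_{\BP^N}$-linear. It annihilates $\sI_X^2$ because $T_l \subset X$, and it annihilates $\sI_Z$ by condition (i). Thus $\sigma$ is a section of the rank $r$ bundle $\sN'(-l)|_{T_l}$, and its zero set is $T_l \cap \Gamma_{l+1}$.

As $l < e_{k+1} \leq \cdots \leq e_c$, formula \eqref{e.top} shows that $c_r(\sN'(-l))$ is a positive multiple of $h^r$. This class is nonzero on $T_l$, because $\dim T_l \geq r$. So $\sigma$ has a zero. Any irreducible component of its zero set has codimension at most $r$ in $T_l$ and can be taken as $T_{l+1}$.
\end{proof}

\begin{proposition}\label{p.transversal}
In Notation \ref{n.Z}, assume $k<c$ and let $F \in I \setminus J$ be a form of degree $e = e_{k+1}$. Then $F_1, \ldots, F_k, F$ are transversal along $X$.
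\end{proposition}

\begin{proof}
Suppose not. Then the section of $(\sN')^*(e)$ induced by $F$ has a nonempty zero set. Let $W$ be one of its irreducible components. Condition \ref{c.numerical} gives $n \geq \sum_{i \leq k} e_i + er$, so
$$ \dim W \geq n - r \geq \sum_{i=1}^k (e_i - 1) + (e-1) r. $$
Since $J$ is radical, there is a point $z \in Z$ with $F(z) \neq 0$, and in particular $z \notin X$. Applying Proposition \ref{p.contact} to this point with $j=e$, we obtain $y \in W \cap \Gamma_e$. Let $\ell$ be the line joining $y$ and $z$.

Let $\mathfrak{m}_y$ be the maximal ideal of $\sO_{\BP^N, y}$. The condition $y \in W$ means that the local equation of $F$ belongs to
$$ \sI_{Z,y} + \mathfrak{m}_y \, \sI_{X,y}. $$
The condition $y \in \Gamma_e$ means that the elements of $\sI_{Z,y}$ vanish identically on $\ell$, and that those of $\sI_{X,y}$ vanish on $\ell$ to order at least $e$ at $y$. So $F|_{\ell}$ vanishes to order at least $e+1$ at $y$. As $F$ has degree $e$, it vanishes on all of $\ell$. This contradicts $F(z) \neq 0$.
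\end{proof}

\begin{proof}[Proof of Theorem \ref{t.numerical}]
Start from $k=0$ and $Z = \BP^N$ in Notation \ref{n.Z}. As long as $k<c$, Lemma \ref{l.Z} (3) and Proposition \ref{p.transversal} allow us to pass from $k$ to $k+1$. When $k=c$, the forms $F_1, \ldots, F_c$ generate $I$ by Lemma \ref{l.Z} (2).
\end{proof}

\section{Proof of Theorem \ref{t.main} and Theorem \ref{t.intro}}\label{s.proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Theorem \ref{t.roots}, the manifold $X$ satisfies Condition \ref{c.numerical}. So it is a complete intersection by Theorem \ref{t.numerical}.
\end{proof}

In view of Example \ref{e.scheme}, this has the following consequence.

\begin{corollary}\label{c.mixed}
Let $X \subset \BP^{n+c}$ be a manifold of dimension $n \geq 3c-2$, defined scheme-theoretically by forms of degrees $d_1 \geq \cdots \geq d_m$. If $d_1 + \cdots + d_c < n$, then $X$ is a complete intersection.
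\end{corollary}

\begin{proof}[Proof of Theorem \ref{t.intro}]
The case $d=1$ is trivial, and the case $d=2$ is the theorem of \cite{IR} stated in Section \ref{s.intro}. If $d \geq 3$, then $n > dc \geq 3c$, and any $c$ of the equations have total degree at most $dc < n$. So Corollary \ref{c.mixed} applies.
\end{proof}

\begin{remark}\label{r.cubic}
For cubic equations with $2c < n \leq 3c$, the manifold $X$ still contains lines through $x$. But Lemma \ref{l.lines} then guarantees a family of dimension only $a + n - 1 - 2c$. This is less than $a+c$, so the relation in Proposition \ref{p.A} (2) no longer determines all the coefficients in \eqref{e.difference}. For $n < 3c-2$ we lose Corollary \ref{c.Barth} as well.
\end{remark}

\section{Nonsingular limits of complete intersections}\label{s.limits}

It is an old question whether a nonsingular flat limit of complete intersections in $\BP^N$ must be a complete intersection; see \cite{EH} for the case of space curves. Since Condition \ref{c.numerical} is topological, Theorem \ref{t.numerical} answers this when the sum of the degrees is at most the dimension.

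\begin{theorem}\label{t.limits}
Let $T$ be a connected nonsingular curve and let $\sX \subset \BP^N \times T$ be a flat family of manifolds of dimension $n$. Suppose that one fiber is a complete intersection of multidegree $(e_1, \ldots, e_c)$ with $e_1 + \cdots + e_c \leq n$. Then every fiber is a complete intersection of the same multidegree.
\end{theorem}

\begin{proof}
The morphism $\sX \to T$ is smooth and proper, hence locally trivial in the differentiable category. The normal bundle of $\sX$ in $\BP^N \times T$ restricts to the normal bundle of each fiber in $\BP^N$. The difference between its total Chern class and $\prod_i (1 + e_i h)$ restricts to zero on one fiber, and therefore on all of them. So every fiber satisfies Condition \ref{c.numerical}, and Theorem \ref{t.numerical} applies.
\end{proof}

\end{document}
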